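\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Sp}{\mathcal{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Mag}{\mathsf{Mag}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\refl}{\mathsf{refl}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\el}{el}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Coherent associativity is not expressible\\ in homotopy type theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
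Multiplications which are associative up to coherent homotopy are basic to topology and higher algebra. Homotopy type theory can describe the grouplike ones, and each finite stage of Stasheff's hierarchy, but it has been an open problem whether it can define $A_\infty$-spaces. We prove that it cannot, not even up to logical equivalence. Any definable property of magmas which holds for all commutative monoids in all $\infty$-toposes also holds for a magma which, for some $n$, has no $A_n$-structure, even locally. Consequently, the theory defines neither $E_d$-spaces, for any $1\le d\le\infty$, nor $A_n$-spaces uniformly in $n$.
\end{abstract}

\section{Introduction}

Since the work of Stasheff \cite{stasheff}, it has been understood that associativity of a multiplication on a space involves infinitely many homotopies, one for each associahedron. Those with at most $n$ inputs make an $A_n$-space, and all of them together an $A_\infty$-space. Degrees of commutativity are measured in a similar way by the $E_d$-spaces \cite{bv}, and these structures are the starting point of higher algebra \cite{ha}.

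Homotopy type theory \cite{book} is a language for spaces and, more generally, for the objects of any $\infty$-topos \cite{universes}. For each numeral $n$, it has a type of $A_n$-spaces. It also has a type of grouplike $E_d$-spaces, because these can be presented by their deloopings \cite{bdr}. Whether it can define $A_\infty$-spaces in general has remained open. The question belongs to the problem of infinite coherence surveyed in \cite{buchholtz}, of which Altenkirch \cite{altenkirch} singles out coherently associative semigroups as a minimal form. The known solutions extend the theory, for instance by a strict equality \cite{acks}. Very recently, Aberl\'e \cite{aberle} has defined coherent semigroups with the help of a single axiom, the parametricity axiom of Lord.

In this paper, we show that some extension is necessary. In fact, we rule out more than a type with the correct homotopy type. One could hope to get by with a condition which merely guarantees that a coherent structure exists. This does work for idempotents, where finitely many coherences suffice \cite{idempotents}. Our main result, Theorem \ref{thm:main}, says that it cannot work for associativity: \emph{no definable property of a binary operation lies between being a commutative monoid and having an $A_n$-structure for each $n$}. The property may use all the resources of the theory, including recursion, quantification over universes and higher inductive types.

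The heart of the argument is the construction, for each $n$, of two left exact endofunctors of the $\infty$-category of spaces which agree on its $(n-1)$-skeleton, but not coherently. They differ by a class in the $n$-th derived limit of a tower of length $\omega_n$. Such classes are provided by a theorem of Mitchell \cite{mitchell}, and they are a familiar source of counterexamples in strong shape theory \cite{mardesic}. Glueing along the two functors gives two $\infty$-toposes, and a certain commutative monoid in the first corresponds to a magma in the second which has no $A_{n+1}$-structure. When we pass to ultraproducts over $n$, the two sides become equivalent.

It then remains to see that type theory respects this equivalence, although the latter does not come from a strict functor between models. For this we use a logical relation, in the manner of \cite{inverse,khs}, restricted to one-to-one correspondences as in \cite{kl,tts}. Such invariance is closely related to the internal language conjecture, on which see the recent preprints \cite{internal,maruyama}. We give a direct proof of the form that we need.

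\section{Setting the stage}

We work in ZFC with a proper class of inaccessible cardinals, and follow \cite{htt} for $\infty$-categories and (Grothendieck) $\infty$-toposes. We write $\Sp$ for the $\infty$-category of spaces, and $\el(F)$ for the $\infty$-category of elements of a functor $F$ with values in $\Sp$. An object of an $\infty$-topos is \emph{inhabited} if its map to $1$ is an effective epimorphism.

By HoTT we mean the theory of \cite{book}, with $\Sigma$-, $\Pi$-, unit and identity types, function extensionality, a cumulative sequence of univalent universes $U_0,U_1,\dots$, and the following inductive types: the empty type, sums, natural numbers, W-types, pushouts and propositional truncations. Computation rules are judgemental for point constructors and propositional for path constructors. As usual, the syntax is identified with the initial model. The type of \emph{magmas} is
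\[
  \Mag \;=\; \textstyle\sum_{X:U_0}(X\to X\to X).
\]

Let $M$ be a magma in an $\infty$-topos $\E$, that is, an object with a map $M\times M\to M$. An \emph{$A_n$-structure} on $M$, for $n\geq2$, consists of two things. The first is a semisimplicial object $Y_0,\dots,Y_n$, truncated at level $n$, whose Segal maps $Y_j\to Y_1^{\,j}$ are equivalences for $0\le j\le n$. The second is an equivalence between $M$ and the magma
\[
  Y_1\times Y_1\simeq Y_2\xrightarrow{\ d_1\ }Y_1 .
\]
This is Stasheff's notion, without units \cite[\S\S4.1.4--4.1.6]{ha}. We call $M$ \emph{locally $A_n$} if it acquires an $A_n$-structure in $\E_{/V}$ for some inhabited $V$. At the other extreme, a \emph{strictly commutative monoid} in $\E$ is a functor to $\E$ from the ordinary Lawvere theory of commutative monoids which preserves finite products. A strictly commutative monoid is an $E_d$-monoid for all $1\le d\le\infty$, and an $E_d$-monoid has an $A_n$-structure for all $n$.

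The rest of this section concerns the interpretation of HoTT. The constructions proper begin in Section \ref{sec:limits}.

\subsection{Models in $\infty$-toposes}

Shulman \cite{universes} shows that every $\infty$-topos is presented by a simplicial model structure on a category of simplicial presheaves with the following properties. The cofibrations are the monomorphisms. The fibrations interpret $\Sigma$-, $\Pi$-, unit and identity types, with function extensionality. For each sufficiently large inaccessible $\kappa$, there is a fibrant univalent universe, closed under these constructions, which classifies the fibrations with $\kappa$-small fibres. Injective model structures are examples. In the $\infty$-topos, this universe classifies the relatively $\kappa$-compact morphisms \cite{stenzel}. Moreover, classifying maps extend along monomorphisms, and this \emph{realignment} property allows a sequence of universes to be made strictly cumulative \cite[\S1.2]{gss}.

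We shall use universes $U_i$ for increasing inaccessibles $\kappa_i$, where $i\le\omega+1$. The last two are not part of the language, but they let us speak of all its types at once. A \emph{model} in $\E$ is a presentation as above, with an interpretation of the inductive types for parameters and motives in $U_\omega$, under which the $U_i$ with $i\leq\omega$ are closed. Objects classified by $U_0$ are called \emph{small}.

Closure of the universes under higher inductive types is not treated in \cite{universes}. Since the argument which supplies it will be needed twice, we spell it out. It rests on an instance of Swan's W-types with reductions \cite{swan}.

\begin{lemma}\label{lem:strict}
In a model category as above, let $\Delta\to\Gamma$ be a map, $P$ a polynomial endofunctor of the slice over $\Delta$ which is defined over $\Gamma$, and $T$ a $P$-algebra. There is a map of algebras $\widehat T\to T$ which is an acyclic fibration and has the following property. After any base change along a map into $\Gamma$, every map of algebras $D\to\widehat T$ which is an acyclic fibration has a section which is a map of algebras.
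\end{lemma}

\begin{proof}
Work in the slice over $T$, on which $P$ induces an endofunctor, and let $\eta:X\to X^+$ be the partial map classifier of this slice. The acyclic fibrations with codomain $T$ are its injective objects, that is, those $X$ for which $\eta$ has a retraction. Let $\widehat T$ be initial among objects equipped with a $P$-algebra structure and a retraction $r$ of $\eta$. Both functors are accessible, so $\widehat T$ is obtained by transfinite iteration \cite{kelly}. The iteration commutes with base change.

Given $\pi:D\to\widehat T$ as in the statement, solve the lifting problem
\[
\begin{array}{ccc}
D & \xrightarrow{\ \mathrm{id}\ } & D\\
{\scriptstyle\eta}\big\downarrow & & \big\downarrow{\scriptstyle\pi}\\
D^+ & \xrightarrow{\ r\pi^+\ } & \widehat T .
\end{array}
\]
This equips $D$ with a retraction which $\pi$ preserves. Initiality gives the section.
\end{proof}

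A \emph{weak structure} for one of our inductive types consists of a type with the appropriate constructors, and an induction principle for motives in $U_\omega$ all of whose computation rules are propositional. For given constructors, having such an induction principle is a proposition, equivalent to homotopy-initiality \cite{ags,sojakova}. By univalence, the type of weak structures is a proposition as well.

\begin{proposition}\label{prop:models}
Every $\infty$-topos has a model, for any sufficiently large $\kappa_i$.
\end{proposition}

\begin{proof}
Fix one of the inductive types, and let $\Gamma_i$ be the context of its parameters, taken in $U_i$. The type exists in the $\infty$-topos \cite{ls}. Over $\Gamma_i$ it is relatively $\kappa_i$-compact, since over each $\kappa_i$-compact object it is built by a colimit construction of length less than $\kappa_i$. So the weak structures with carrier in $U_i$ form an acyclic fibration over $\Gamma_i$. Choose sections successively, each extending the earlier ones, ending with a weak structure $T$ over $\Gamma_\omega$.

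The point constructors make $T$ an algebra for a polynomial functor. Replace it by the $\widehat T$ of Lemma \ref{lem:strict}. Path constructors lift along $\widehat T\to T$, so this is again a weak structure. Its fibres over $\Gamma_i$ are still $\kappa_i$-small, by inaccessibility, so realignment gives it compatible codes in the $U_i$.

Now pass to the generic context of a motive $D$ and methods for it. Weak induction gives a section $s$ of $D$ and paths $\beta$ which witness the computation rules for point constructors. These paths make the contractible family
\[
  D'(t)=\textstyle\sum_{d:D(t)}(d=s(t))
\]
into an algebra over $\widehat T$, in such a way that the projection to $D$ is a map of algebras. The lemma provides a section $(s',h)$ of $D'$ which is a map of algebras. Thus $s'$ computes judgementally on point constructors, and $h$ identifies $(s',\refl)$ with $(s,\beta)$. The computation rules for path constructors transport along this identification. Everything was done in generic contexts, so it is stable under substitution.
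\end{proof}

\subsection{Invariance under equivalence}

Let $\M_n$ be a model in $\E_n$ for each $n$, all with the same $\kappa_i$, and fix an ultrafilter on the set of indices. The ultraproduct $\M$ of the categories of fibrant objects interprets HoTT, every term being interpreted index by index (compare \cite{rasekh}). It is enriched in Kan complexes, and its coherent nerve is the ultraproduct $\E$ of the $\E_n$. Finite limits and dependent products in $\E$ are also computed index by index. Call a morphism of $\E$ \emph{$i$-small} if it is represented by relatively $\kappa_i$-compact morphisms. Let $\M'$ and $\E'$ arise in the same way from a second sequence.

\begin{proposition}\label{prop:invariance}
Let $H:\E\to\E'$ be an equivalence which preserves and reflects $i$-small morphisms for every $i$, and let $\PP:\Mag\to U_j$ be a closed term. If $M$ and $M'$ are small magmas with $HM\simeq M'$, then $H(\PP(M))\simeq\PP(M')$.
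\end{proposition}

\begin{proof}
We map $\M$ and $\M'$ into a common model $\V$, and then interpret HoTT by correspondences between the two images.

\emph{The two functors.} Choose a simplicial category $\C$ with Dwyer--Kan equivalences $q:\C\to\M$ and $q':\C\to\M'$ such that $q'\simeq Hq$. Let $\V$ be the category of simplicial presheaves on $\C$, formed in a larger set-theoretic universe, with the injective model structure. Let $L$ be a projectively cofibrant replacement of the hom functor of $\C$, and put
\[
  (F\Gamma)(c)=\Hom\bigl(L(-,c),\,\M(q-,\Gamma)\bigr).
\]
Define $F'$ likewise. The left adjoint of $\Hom(L,-)$ takes levelwise acyclic cofibrations to projective ones. This follows by cell induction, since for the representable bimodule $\C(-,c_1)\times\C(c_0,-)$ it sends $X$ to $\C(-,c_1)\times X(c_0)$. Hence $F$ and $F'$ preserve fibrations. They also preserve terminal objects, monomorphisms and pullbacks of fibrations. As each $L(-,c)$ is a projectively cofibrant replacement of a representable, they present the functors $yH$ and $y$, where $y$ is the Yoneda embedding of $\E'$. In particular, they preserve dependent products and identity types up to equivalence.

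Choose cumulative universes $V_i$ in $\V$, with $V_0$ so large that it classifies the images of the universal fibrations over $U_{\omega+1}$, and fix classifying maps. Each type $A$ over $\Gamma$ then gives a type $FA$ over $F\Gamma$, strictly naturally in $\Gamma$. The same holds for $F'$.

\emph{Correspondences.} We define a new interpretation. Its contexts are triples $(\Gamma,\Gamma',\Gamma^\bullet\to F\Gamma\times F'\Gamma')$. A type of level $i$ consists of types $A$ and $A'$ of that level, and a family
\[
  \Gamma^\bullet,\ a:FA,\ a':F'A'\ \vdash\ A^\bullet(a,a'):V_i
\]
which is \emph{one-to-one}. This means that both projections from $\sum_{a,a'}A^\bullet(a,a')$, to $FA$ and to $F'A'$, are equivalences over $\Gamma^\bullet$. A term consists of terms $t$ and $t'$, and a term of $A^\bullet(Ft,F't')$. Contexts are extended by the variables $a$, $a'$ and $r:A^\bullet(a,a')$.

We must lift all the structure of HoTT so that the projections to $\M$ and $\M'$ preserve it strictly. The unit type has the trivial relation. For sums and products we take
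\begin{align*}
 (\Sigma_AB)^\bullet((a,b),(a',b'))&=\textstyle\sum_{r:A^\bullet(a,a')}B^\bullet_r(b,b'),\\
 (\Pi_AB)^\bullet(g,g')&=\textstyle\prod_{a,a'}\prod_{r:A^\bullet(a,a')}B^\bullet_r(ga,g'a').
\end{align*}
Their rules follow from those in $\V$. They are one-to-one, by function extensionality and because $F$ and $F'$ preserve dependent products.

Given $r:A^\bullet(a,a')$ and $s:A^\bullet(b,b')$, relate $p:F(a=b)$ and $p':F'(a'=b')$ by the identity type
\[
  (a,\refl,a',\refl,r)=(b,p,b',p',s),
\]
formed in the type of all quintuples $(b,p,b',p',s)$. Based path induction in $\V$ gives the eliminator, with its judgemental computation rule. After summing over $(b,b',s)$, the total type of this relation becomes contractible, and so do $F(a=b)$ and $F'(a'=b')$. So the relation is one-to-one.

For the universe, let $U_i^\bullet(A,A')$ be the subobject of $FA\times F'A'\to V_i$ consisting of the one-to-one relations. Levelwise it is a union of connected components, so its inclusion is a fibration, and it is classified by $V_{i+1}$. Terms of this universe are precisely the types of level $i$. By univalence of $V_i$, the type $U_i^\bullet(A,A')$ is equivalent to $FA=F'A'$, so its total type is the homotopy pullback of
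\[
  FU_i\longrightarrow V_i\longleftarrow F'U_i .
\]
Both maps are embeddings, since $F(A=B)\simeq F(A\simeq B)\simeq(FA\simeq FB)$, and similarly for $F'$. They have the same image, by the hypothesis on $i$-small morphisms. So $U_i^\bullet$ is one-to-one. The formulas for the other type formers do not depend on the level, so the hierarchy is cumulative.

\emph{Axioms and inductive types.} A one-to-one relation between contractible types has contractible fibres. Therefore, any two proofs of a proposition, in $\M$ and in $\M'$, lift to a term of the new interpretation. This gives function extensionality and univalence.

It also lifts the inductive types of $\M$ and $\M'$ to weak structures, which we choose level by level as in Proposition \ref{prop:models}. Consider such a lift $(T,T',T^\bullet)$. The third components of its point constructors make $T^\bullet$ an algebra for a polynomial endofunctor of the slice of $\V$ over the context $(\Gamma^\bullet,FT,F'T')$. We replace it by $\widehat{T^\bullet}$, which is still one-to-one, and lift the path constructors. Having an induction principle is a proposition, so the given eliminators of $T$ and $T'$ lift once more.

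Since those two eliminators compute judgementally, the third component of a motive, evaluated at them, is an algebra over $\widehat{T^\bullet}$. Over the pair $(\refl,\refl)$, the relation on paths is equivalent to the identity type of third components. So the third component of the lifted eliminator is a section of this algebra with propositional computation rules. We correct it exactly as in the proof of Proposition \ref{prop:models}, which leaves the first two components unchanged. This completes the interpretation of HoTT.

\emph{Conclusion.} The equivalence $HM\simeq M'$ gives an equivalence $h:FM\to F'M'$ which commutes with the multiplications up to homotopy. The relation $h(x)=x'$, with this homotopy, makes $(M,M')$ into a term of $\Mag$ in the new interpretation. Apply $\PP$ to it. As the projections are strict, the result is a one-to-one relation between $F(\PP(M))$ and $F'(\PP(M'))$. Hence $yH(\PP(M))\simeq y(\PP(M'))$, and $y$ is fully faithful.
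\end{proof}

\section{Coherence and derived limits}\label{sec:limits}

In this section and the next, we fix $n\ge2$ and put $\lambda=\omega_n$. A \emph{tower} is a functor on $\lambda^{\op}$, with values in $\Sp$ unless we say otherwise. We first find two towers which agree below each level. Then we build from any tower a functor which, at each of its points, sees only a bounded part of that tower.

\subsection{A twisted tower}

Mitchell's theorem \cite{mitchell} says that $\omega_n^{\op}$ has cohomological dimension $n+1$ over any non-zero ring. Thus $\lim^{n+2}$ vanishes on towers of rational vector spaces, while $\lim^{n+1}$ does not. We need the following standard consequence.

\begin{lemma}\label{lem:mitchell}
There is a non-zero rational vector space $W$ such that the tower
\[
  G(\gamma)=\textstyle\bigoplus_{\beta<\gamma}W,
\]
with the projections as transition maps, has $\lim^nG\ne0$.
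\end{lemma}

\begin{proof}
Take a tower with non-zero $\lim^{n+1}$. For $W$ large enough, it is a quotient of the tower $G'(\gamma)=\bigoplus_{\gamma\le\beta<\lambda}W$, whose transition maps are the inclusions. Since $\lim^{n+1}$ is right exact, $\lim^{n+1}G'\ne0$. Now $G$ is the quotient of the constant tower $\bigoplus_{\beta<\lambda}W$ by $G'$, and constant towers have no higher limits. So $\lim^nG\cong\lim^{n+1}G'$.
\end{proof}

Fix a non-zero class $\xi\in\lim^nG$, and regard it as a map of towers $1\to K(G,n)$. It classifies a torsor $Z_\xi$ under the group $Z_0=K(G,n-1)$. Each space $Z_\xi(\gamma)$ is $(n-2)$-connected and $(n-1)$-truncated, and
\begin{equation}\label{eq:torsor}
  \lim Z_\xi=\emptyset,\qquad
  Z_\xi\times Z_0\simeq Z_\xi\times Z_\xi\quad\text{over the first factor.}
\end{equation}

The absence of a point is already visible in dimension $n$. Let $C$ be the poset of non-empty subsets of $\lambda$ with at most $n+1$ elements, with an arrow $\tau\to\tau'$ when $\tau\supseteq\tau'$. Taking maxima is a functor $\max:C\to\lambda^{\op}$.

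\begin{lemma}\label{lem:chains}
The limit of $Z_\xi\circ\max$ is empty.
\end{lemma}

\begin{proof}
This limit is $\Map(\max_!1,Z_\xi)$, where $\max_!$ is left Kan extension. The space $(\max_!1)(\gamma)$ is the classifying space of the poset of those $\tau$ with $\max\tau\ge\gamma$. By $\tau\mapsto\tau\cap[\gamma,\lambda)$, it deformation retracts onto the barycentric subdivision of the $n$-skeleton of the simplex with vertices $[\gamma,\lambda)$. So it is $(n-1)$-connected. As $Z_\xi$ is $(n-1)$-truncated, the limit is equivalent to $\Map(1,Z_\xi)$, which is empty.
\end{proof}

\subsection{Left exact functors from towers}

For $\delta\le\lambda$, let $R_\delta$ be the wedge of circles indexed by the ordinals $\beta<\delta$. Collapsing circles makes these spaces into an inverse system, and we put
\[
  B(X)=\colim_{\delta<\lambda}\Map(R_\delta,X).
\]
This is an accessible left exact functor, with a natural map to $\Map(R_\lambda,X)$. So an object $e$ of $\el(B)$ determines a pointed space $X$ with loops $t_\beta$, for $\beta<\lambda$, which are null-homotopic from some index on. The \emph{height} $\sigma(e)<\lambda$ is the least $\alpha$ such that $t_\beta$ is null-homotopic for all $\beta\ge\alpha$. Maps preserve null-homotopic loops, so we have a functor
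\[
  \sigma:\el(B)\to\lambda^{\op}.
\]

The loop $t_\beta$ acts on $\Omega^2X$. Subtracting the identity, by means of the loop sum, gives a natural pointed self-map $t_\beta-1$ of $\Omega^2X$. Define
\[
  Q_\beta(e)=\colim\bigl(\Omega^2X\xrightarrow{\,t_\beta-1\,}\Omega^2X\xrightarrow{\,t_\beta-1\,}\cdots\bigr).
\]
Then $\pi_jQ_\beta(e)=\pi_{j+2}(X)[(t_\beta-1)^{-1}]$ for all $j\geq 0$. In particular, $Q_\beta(e)$ is contractible when $t_\beta$ is null-homotopic.

For a pointed space $Q$, let $Q[\beta]$ be the pointed tower which is $Q$ at the levels above $\beta$ and a point at the others. For $\delta<\lambda$, put
\[
  N_\delta(e)=\colim_{s}\ \prod_{\beta\in s}Q_\beta(e)[\beta],
\]
where $s$ ranges over the finite subsets of $[\delta,\lambda)$, and write $N=N_0$. So $N_\delta(e)(\gamma)$ is the weak product of the $Q_\beta(e)$ with $\delta\le\beta<\gamma$. The following properties are immediate.
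\begin{enumerate}
\item[(a)] $N_\delta$ is a left exact functor to pointed towers, and commutes with filtered colimits of spaces under $R_\lambda$. It inverts any map which is an equivalence on the components of the base points.
\item[(b)] Restriction and projection give a natural equivalence
\[
  N(e)(\gamma)\simeq N(e)(\min(\gamma,\delta))\times N_\delta(e)(\gamma).
\]
\item[(c)] $N_\delta(e)$ is contractible when $\delta\ge\sigma(e)$.
\end{enumerate}

Given a tower $Z$, we now define $\Phi_Z:\Sp\to\Sp$ by
\[
  \Phi_Z(X)=\sum_{e\in B(X)}\Map(Z,N(e)).
\]
More formally, $\el(\Phi_Z)$ is the left fibration over $\el(B)$ classified by the functor $\Map(Z,N(-))$. We abbreviate $\Phi_{Z_0}$ and $\Phi_{Z_\xi}$ to $\Phi_0$ and $\Phi_\xi$.

\begin{lemma}\label{lem:lex}
The functor $\Phi_Z$ is left exact and accessible, and $\Phi_Z(\emptyset)=\emptyset$.
\end{lemma}

\begin{proof}
A functor to $\Sp$ on an $\infty$-category with finite limits is left exact precisely when its category of elements has finite limits, preserved by the projection. This holds for both left fibrations in $\el(\Phi_Z)\to\el(B)\to\Sp$, hence for their composite. For large regular $\kappa$, both $B$ and $\Map(Z,-)$ preserve $\kappa$-filtered colimits. Looking at the fibres over $B$, and using (a), we see that $\Phi_Z$ does too. Finally, $B(\emptyset)$ is empty.
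\end{proof}

We call a point $(e,f)$ of $\Phi_Z(X)$ \emph{tight} if $f:Z\to N(e)$ is an equivalence at every level $\gamma\le\sigma(e)$. Its height is that of $e$. Our two functors cannot be told apart by diagrams of dimension less than $n$.

\begin{proposition}\label{prop:skeleton}
On the $(n-1)$-skeleton of the simplicial set $\Sp$, there is a natural equivalence $\theta:\Phi_0\simeq\Phi_\xi$ over $B$ which preserves tight points.
\end{proposition}

\begin{proof}
Let $L$ be the skeleton, and let $E\to E_0\to L$ be the pullbacks to $L$ of $\el(B)$ and of the category of elements of the set-valued functor $\pi_0B$. A simplex of $E_0$ is determined by its first vertex and its image in $L$. So a simplex over a degenerate simplex is degenerate, and $E_0$ has dimension at most $n-1$.

The height function factors through $E_0$. The left fibration over $E_0$ classified by $Z_\xi\circ\sigma$ has $(n-2)$-connected fibres, so it has a section, by induction over the simplices. Pull the section back to $E$. If $[\alpha]$ denotes the representable tower, which is a point up to level $\alpha$ and empty above, we obtain maps $[\sigma(e)]\to Z_\xi$, natural in $e\in E$. Pulling back the equivalence in \eqref{eq:torsor} along them gives a natural equivalence
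\begin{equation}\label{eq:local}
  [\sigma(e)]\times Z_0\simeq[\sigma(e)]\times Z_\xi .
\end{equation}

By (b) and (c), the tower $N(e)$ is constant from level $\sigma(e)$ on. It is therefore the right Kan extension of its restriction to the levels $\gamma\le\sigma(e)$. Hence the natural map
\[
  \Map(Z,N(e))\to\Map([\sigma(e)]\times Z,N(e))
\]
is an equivalence for every $Z$. Together with \eqref{eq:local}, this gives an equivalence $\Map(Z_0,N(-))\simeq\Map(Z_\xi,N(-))$ of functors on $E$, and thus an equivalence $\theta$ of the composite left fibrations over $L$. At the levels $\gamma\le\sigma(e)$, it acts by composition with an equivalence. So it preserves tightness.
\end{proof}

On the untwisted side, tight points of all heights fit together coherently.

\begin{proposition}\label{prop:diagram}
There is a functor $\lambda^{\op}\to\el(\Phi_0)$ whose value $(X_\alpha,x_\alpha)$ at $\alpha$ is tight of height $\alpha$.
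\end{proposition}

\begin{proof}
Let the free group $\pi_1R_\alpha$ act on $G(\alpha)$, with the $\beta$-th generator acting by $-1$ on the $\beta$-th summand and trivially on the others. Let $X_\alpha$ be the homotopy orbit space of the induced action on $K(G(\alpha),n+1)$. It comes with a zero section $R_\alpha\to X_\alpha$. The transition maps of $G$ are equivariant for the collapse maps, so all this is functorial in $\alpha\in\lambda^{\op}$.

The projections from the pro-space $(R_\delta)_{\delta<\lambda}$ to its terms form a cone. Composed with the zero sections, they give points $e_\alpha\in B(X_\alpha)$ which are functorial in $\alpha$, and $\sigma(e_\alpha)=\alpha$.

The only homotopy group of $Q_\beta(e_\alpha)$ lies in degree $n-1$. It is the $\beta$-th summand of $G(\alpha)$ if $\beta<\alpha$, and zero otherwise. A diagram of pointed Eilenberg--Mac\,Lane spaces of a fixed degree is determined by its diagram of groups. Therefore
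\[
  N(e_\alpha)(\gamma)\simeq K\bigl(G(\min(\alpha,\gamma)),\,n-1\bigr),
\]
naturally in $\alpha$ and $\gamma$. The transition maps of $G$ now give compatible maps $f_\alpha:Z_0\to N(e_\alpha)$, which are equivalences up to level $\alpha$. Take $x_\alpha=(e_\alpha,f_\alpha)$.
\end{proof}

\section{Coherence and glueing}

We next turn the difference between $\Phi_0$ and $\Phi_\xi$ into a difference between two magmas. For $\Phi=\Phi_Z$, let $\Gl(\Phi)$ be the Artin glueing \cite{wraith} along $\Phi$. Its objects are the triples $(X,Y,p:Y\to\Phi X)$. We call $X$ the \emph{open part} and $Y$ the \emph{closed part}.

\begin{lemma}\label{lem:glue}
$\Gl(\Phi)$ is an $\infty$-topos, in which colimits and finite limits are computed on the two parts. An object is inhabited if and only if its closed part is non-empty. For large inaccessible $\kappa$, a morphism is relatively $\kappa$-compact if and only if both its parts have $\kappa$-small fibres.
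\end{lemma}

\begin{proof}
By Lemma \ref{lem:lex}, $\Gl(\Phi)$ is accessible, and the conservative functor $\Gl(\Phi)\to\Sp\times\Sp$ creates colimits and finite limits. So $\Gl(\Phi)$ is presentable and inherits the Giraud axioms. Effective epimorphisms are detected on the two parts, and $X$ is non-empty whenever $Y$ is.

Let $\Phi$ preserve $\kappa$-filtered colimits. Then so does the right adjoint $(X,Y)\mapsto(X,Y\times\Phi X)$ of the functor above. Hence $\kappa$-compact objects have $\kappa$-small parts. The converse follows from the formula
\[
  \Map(X,X')\times_{\Map(Y,\Phi X')}\Map(Y,Y')
\]
for mapping spaces. The claim about morphisms follows on writing the codomain as a $\kappa$-filtered colimit of $\kappa$-compact objects.
\end{proof}

We identify $\el(\Phi)$ with the full subcategory of $\Gl(\Phi)$ on the objects whose closed part is a point. Proposition \ref{prop:diagram} thus gives a diagram of objects $D_\alpha=(X_\alpha,1,x_\alpha)$ in $\Gl(\Phi_0)$. Put
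\[
  M=\{1\}\ \sqcup\ \{\varepsilon_\alpha\mid\alpha<\lambda\}\ \sqcup\ \coprod_{\alpha<\lambda}D_\alpha\ \sqcup\ \{0\},
\]
where each named element stands for a copy of the terminal object. We define a commutative multiplication on $M$ as follows. The element $1$ is neutral, $0$ is absorbing, and $\varepsilon_\alpha\varepsilon_\beta=\varepsilon_{\min(\alpha,\beta)}$. Multiplication by $\varepsilon_\beta$ on $D_\alpha$ is the transition map $D_\alpha\to D_{\min(\alpha,\beta)}$. On $D_\alpha\times D_\beta$, the product is $0$.

\begin{lemma}\label{lem:monoid}
This multiplication extends to the structure of a strictly commutative monoid on $M$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be obtained from $\lambda^{\op}$ by freely adjoining finite products. This is an ordinary category. In presheaves on $\mathcal D$, with the representables in place of the $D_\alpha$, our formulas define a presheaf of ordinary commutative monoids. The diagram $(D_\alpha)$ extends to a functor $\mathcal D\to\Gl(\Phi_0)$ which preserves finite products. So does its cocontinuous extension to presheaves, because products distribute over colimits. This extension takes the monoid to $M$.
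\end{proof}

Write $M=(X,K,p)$. The closed part $K$ is a discrete commutative monoid. Its elements are $1$, $0$, the $\varepsilon_\alpha$, and one element $a_\alpha$ for each $D_\alpha$, with $a_\alpha\varepsilon_\beta=a_{\min(\alpha,\beta)}$. By (a), the point $p(a_\alpha)$ is tight of height $\alpha$. The base point of $p(\varepsilon_\alpha)$ lies in a contractible component of $X$. Both facts remain true for the map $p'=\theta_X\circ p:K\to\Phi_\xi X$, and they are enough to obstruct coherence.

\begin{proposition}\label{prop:obstruction}
Let $M'$ be a magma in $\Gl(\Phi_\xi)$ with underlying object $(X,K,p')$, whose multiplication on the closed part is that of $K$. Then $M'$ is not locally $A_{n+1}$.
\end{proposition}

\begin{proof}
Suppose that $M'$ has an $A_{n+1}$-structure $Y$ over an inhabited object $V$. Restricting to a point of the closed part of $V$, we may assume that $V$ lies in $\el(\Phi_\xi)$. Let $\delta$ be its height. We have $Y_j\simeq V\times(M')^j$. The closed part of $Y$ is a truncated semisimplicial set satisfying the Segal condition, so it is the truncated nerve of $K$.

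To $\tau=\{\alpha_1>\dots>\alpha_j\}$ in $C$, assign the simplex
\[
  c(\tau)=(a_{\alpha_1},\varepsilon_{\alpha_2},\dots,\varepsilon_{\alpha_j})\in K^j .
\]
For $j\geq2$ and $1\le i\le j$, its $i$-th face is $c(\tau\setminus\{\alpha_i\})$. So $c$ is a functor from $C$ to the category of elements of the closed part of $Y$. Applying the structure maps of the $Y_j$, we obtain a functor
\[
  C\to\el(\Phi_\xi),\qquad\tau\mapsto(e_\tau,f_\tau).
\]
Its value at $\tau$ is the product in $\el(\Phi_\xi)$ of $V$, of $p'(a_{\alpha_1})$, and of the $p'(\varepsilon_{\alpha_i})$ with $i\geq 2$.

Write $\alpha=\max\tau$. The transition map of $Z_\xi$, together with $f_\tau$ followed by the projection $N\to N_\delta$, gives a map
\[
  g_\tau:Z_\xi(\alpha)\longrightarrow Z_\xi(\min(\alpha,\delta))\times N_\delta(e_\tau)(\alpha).
\]
These maps form a natural transformation of functors on $C$. We claim that each is an equivalence. The functor $N_\delta$ preserves products. It is trivial on the factor $V$ by (c), and on the factors $p'(\varepsilon_{\alpha_i})$ by (a). So, in checking the claim, we may replace $(e_\tau,f_\tau)$ by $p'(a_\alpha)$. This point is tight of height $\alpha$, and hence identifies $g_\tau$ with the equivalence in (b).

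Now the limit over $C$ of the codomain of $g$ is non-empty. Indeed, any point of $Z_\xi(\delta)$ gives a point of the limit of the first factor, and the second factor is a diagram of pointed spaces. So the limit of $Z_\xi\circ\max$ is non-empty, which contradicts Lemma \ref{lem:chains}.
\end{proof}

\section{Coherence and ultraproducts}

We now let $n$ vary, and indicate it by a superscript. Put $\E_n=\Gl(\Phi^n_0)$ and $\E'_n=\Gl(\Phi^n_\xi)$. Choose inaccessibles $\kappa_i$ so large that Proposition \ref{prop:models} and Lemma \ref{lem:glue} apply to all these $\infty$-toposes, and that all the monoids $M^n$ are small. Choose models accordingly. Fix a non-principal ultrafilter, and let $\E$ and $\E'$ be the two ultraproducts. In the ultraproduct, the partial equivalences $\theta^n$ become a total one.

\begin{proposition}\label{prop:ultra}
There is an equivalence $H:\E\to\E'$ which commutes with taking open and closed parts, and which sends the class of $(X^n,Y^n,p^n)$ to that of $(X^n,Y^n,\theta^np^n)$. It preserves and reflects $i$-small morphisms.
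\end{proposition}

\begin{proof}
Let $\Sp^*$ be the ultrapower of the simplicial set $\Sp$, and let $\Phi_0^*$ and $\Phi_\xi^*$ be its endofunctors induced by the two sequences. Ultraproducts commute with finite limits and with exponentiation by $\Delta^1$. So $\E$ and $\E'$ are the comma categories $\Sp^*\!\downarrow\Phi_0^*$ and $\Sp^*\!\downarrow\Phi_\xi^*$.

An $m$-simplex of $\Sp^*$ is represented by a sequence of $m$-simplices of $\Sp$. The $n$-th of these lies in the $(n-1)$-skeleton as soon as $n>m$. As the ultrafilter is non-principal, it follows that $\Sp^*$ is also the ultraproduct of the skeleta $\mathrm{sk}_{n-1}\Sp$. Hence the $\theta^n$ of Proposition \ref{prop:skeleton} define a natural equivalence $\Phi_0^*\simeq\Phi_\xi^*$ on the whole of $\Sp^*$. Let $H$ be the induced equivalence of comma categories. The last claim follows from Lemma \ref{lem:glue}.
\end{proof}

We have now assembled everything needed for the main result.

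\begin{theorem}\label{thm:main}
Let $\PP:\Mag\to U_j$ be a closed term of HoTT. Suppose that, in every model, $\PP(M)$ is inhabited whenever $M$ underlies a small strictly commutative monoid. Then there are a number $n$, a model, and a small magma $M'$ in it, such that $\PP(M')$ is inhabited but $M'$ is not locally $A_{n+1}$.
\end{theorem}

\begin{proof}
The monoids $M^n$ of Lemma \ref{lem:monoid} represent a magma $M$ in $\E$. Represent the magma $HM$ by a sequence of small magmas $M'^{\,n}$ in $\E'_n$. By Proposition \ref{prop:ultra}, almost all the $M'^{\,n}$ satisfy the hypothesis of Proposition \ref{prop:obstruction}. So, for almost all $n$, the magma $M'^{\,n}$ is not locally $A_{n+1}$.

By assumption, each $\PP(M^n)$ has a non-empty closed part. By Proposition \ref{prop:invariance}, we have $H(\PP(M))\simeq\PP(HM)$, and $H$ does not change closed parts. So $\PP(M'^{\,n})$ has a non-empty closed part for almost all $n$, and is then inhabited by Lemma \ref{lem:glue}.
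\end{proof}

Every notion of coherent multiplication between the two extremes is therefore undefinable.

\begin{corollary}\label{cor:ed}
Let $1\le d\le\infty$. There is no closed term $\PP:\Mag\to U_j$ such that, in every model, $\PP(M)$ is inhabited precisely when $M$ locally extends to an $E_d$-monoid. In particular, there is no closed type $T$, with a closed term $u:T\to\Mag$, which is interpreted in every model as the classifier of small $E_d$-monoids and its forgetful map. The same holds for $A_\infty$-spaces, with or without unit, and for strictly commutative monoids.
\end{corollary}

\begin{proof}
A strictly commutative monoid carries each of these structures, and each of them gives an $A_n$-structure for every $n$. So the first claim follows from Theorem \ref{thm:main}. For the second, let $\PP(M)$ be the fibre of $u$ over $M$.
\end{proof}

There is also a purely syntactic form of the result. For each numeral $n\geq2$, an $A_n$-structure consists of finitely many cells, and we write $\mathsf A_n(M)$ for the iterated $\Sigma$-type which lists them.

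\begin{corollary}
There is no closed term $\mathsf A:\mathbb N\to\Mag\to U_j$ such that, for every numeral $n\ge2$, HoTT proves
\[
  \textstyle\prod_{M:\Mag}\ \bigl(\|\mathsf A(n,M)\|\leftrightarrow\|\mathsf A_n(M)\|\bigr).
\]
\end{corollary}

\begin{proof}
Put $\PP(M)=\prod_{k:\mathbb N}\|\mathsf A(k+2,M)\|$. In an $\infty$-topos, $\mathbb N$ is the coproduct of its numerals. So $\PP(M)$ would be inhabited precisely when $M$ is locally $A_n$ for every $n$, contrary to Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
Nothing is gained by letting $\PP$ depend on further definable structure, such as a unit, an associator or an $A_m$-structure for a fixed $m$, since this can be absorbed into $\PP$ by a $\Sigma$-type. Similarly, the counterexample $M'$ can be required to have any finitely many definable properties of strictly commutative monoids at once.
\end{remark}

\begin{remark}
The proof of Proposition \ref{prop:invariance} lifts any axiom which is a proposition. So all the results hold for HoTT extended by propositions which are true in the $\E_n$ and $\E'_n$. Propositional resizing is one of these \cite{universes}. Whitehead's principle is another, because the open and closed parts are jointly conservative points of $\Gl(\Phi)$.
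\end{remark}

\section{Concluding remarks}

The example shows why monoids behave differently from groups. The components $X_\alpha$ of our monoid have larger and larger heights, and multiplication by an idempotent $\varepsilon_\beta$ moves them downwards. In this way, the nerve of $\omega_n$ appears in the nerve of the monoid, together with the class $\xi$. In a grouplike space, multiplication by any element is an equivalence, and no such descent is possible.

Our $\infty$-toposes are not Boolean, and our monoids have uncountably many components. The argument therefore does not address classical axioms, or the definability of coherent structures on restricted classes of types, such as the parametric subuniverse of \cite{aberle}. What it establishes is that a general theory of coherent monoids requires an addition to the language or to the axioms, even if one only wants to say that a given multiplication can be made coherent.

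\end{document}
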